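\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{url}
\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\p}[1]{\medskip \noindent \emph{#1}.}
\newcommand{\bn}{\noindent}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\MTSO}{MTSO}
\DeclareMathOperator{\HH}{H}
\newcommand{\tHH}{\widetilde{\HH}}
\newcommand{\tC}{\widetilde{C}}

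\begin{document}

\title{The stable homology of the moduli space of unramified $G$--covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group. We compute the $k$th integral homology group of every component of the moduli space of connected unramified $G$--covers of genus $g$ curves when $g \geq 2k+|G|+2$. After inverting $|G|$ it agrees with that of the moduli space of curves. This proves a conjecture of Landesman and Levy, in a range whose slope does not depend on $G$.
\end{abstract}

\maketitle

\section{Introduction}\label{introsection}

Let $S_g^r$ denote a compact, connected, oriented surface of genus $g$ with $r$ boundary components, and write $S_g = S_g^0$. Throughout this paper $G$ is a finite group, and a \emph{$G$--cover} is a principal $G$--bundle. Let $M_g$ be the moduli stack of smooth complex curves of genus $g$. Let $M_g(G)$ be the moduli stack of such curves together with a connected unramified $G$--cover. The homology of a stack means the homology of its homotopy type.

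\p{The homology of $M_g(G)$} Harer~\cite{Harer} showed that $\HH_k(M_g;\Z)$ is independent of $g$ for $g \gg k$. Madsen and Weiss~\cite{MW} identified the stable value with the homology of a component $\Omega_0^\infty \MTSO(2)$ of an infinite loop space. Landesman and Levy~\cite[Section 11.5]{LL} conjectured that each component of $M_g(G)$ has the homology of $M_g$ in a linear range of degrees. We prove this with $|G|$ inverted, and we also determine what happens at the primes dividing $|G|$.

\begin{theorem}\label{mainthm}
Let $k \geq 0$ and $g \geq 2k + |G| + 2$. Let $C$ be a connected component of $M_g(G)$.
\begin{enumerate}[label=(\alph*)]
\item There is an isomorphism $\HH_k(C;\Z) \cong \HH_k\left(\Omega_0^\infty(\MTSO(2) \wedge BG_+);\Z\right)$.
\item The forgetful map induces an isomorphism $\HH_k(C;\Z[1/|G|]) \cong \HH_k(M_g;\Z[1/|G|])$.
\end{enumerate}
\end{theorem}

\bn Part (b) is false with integer coefficients. For example, if $G = \Z/2$ and $g \geq 4$, then Sato~\cite{Sato} showed that $\HH_1(C;\Z) = \Z/4$, while $\HH_1(M_g;\Z) = 0$.

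\p{Application of Theorem~\ref{mainthm} to finite index subgroups} Let $\varphi: \pi_1(S_g) \to G$ be a surjection, and let $\Mod(S_g,\varphi)$ be the stabilizer of its conjugacy class in the mapping class group. The corresponding component of $M_g(G)$ is a classifying space for an extension of $\Mod(S_g,\varphi)$ by the center of $G$. Hence $\Mod(S_g,\varphi)$ and $\Mod(S_g)$ have the same $\Z[1/|G|]$--homology in the range of Theorem~\ref{mainthm}. In that range, the rational cohomology of $\Mod(S_g,\varphi)$ is a polynomial ring on the Miller--Morita--Mumford classes.

\p{Earlier work} The case $k=0$ is due in large genus to Dunfield and Thurston~\cite{DT}. For abelian $G$, the rational form of Theorem~\ref{mainthm}(b) holds in a quadratic range by Putman's theorem on level structures~\cite{PutmanLevel}. Gaifullin's recent work on the Torelli group~\cite{Gaifullin} gives another approach to the abelian case. Cohen and Madsen~\cite{CM} and Randal-Williams~\cite{RW} proved the analogue of Theorem~\ref{mainthm}(a) with $BG$ replaced by a simply connected space. For general finite $G$ the closest result is Putman's stability theorem for surfaces with boundary~\cite{PutmanPartial}, which we discuss below. The parallel problem for branched covers of the line, in which the number of branch points grows, was studied by Ellenberg--Venkatesh--Westerland~\cite{EVW}, Landesman--Levy~\cite{LL} and Ma~\cite{Ma}.

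\subsection{The strategy of the proof of Theorem~\ref{mainthm}}

Let $S$ be a surface with nonempty boundary, and fix a $G$--cover $P$ of $\partial S$. Let $\cM(S,P)$ be the moduli space of $G$--covers of $S$ that extend $P$. Adding a handle over which the cover is trivial gives a \emph{stabilization map} $\sigma$. The range in Theorem~\ref{mainthm} comes from the following result.

\begin{theorem}\label{stabthm}
Let $r \geq 1$ and $g \geq 2k+|G|+3$. For every $P$, the map
\begin{displaymath}
\sigma: \HH_k(\cM(S_{g-1}^r,P);\Z) \to \HH_k(\cM(S_g^r,P);\Z)
\end{displaymath}
is an isomorphism.
\end{theorem}

\bn Given Theorem~\ref{stabthm}, two tasks remain.
\begin{itemize}
\item We must show that, for connected covers, inverting $\sigma$ also inverts the handles over which the cover is nontrivial. The stable homology is then given by a theorem of Galatius and Randal-Williams~\cite{GRWmonoids}.
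\item We must pass from surfaces with boundary to closed surfaces.
\end{itemize}
Both tasks reduce to showing that a certain operator on homology is unipotent. Unipotence plays a similar role in~\cite{Gaifullin}, where it has a different source. Galatius and Randal-Williams~\cite{GRWII} have a very general theorem of the same kind for infinitely stabilized manifolds of even dimension. We claim no novelty for this purely stable part of the argument beyond the elementary proof given here.

\subsection{The complex of trivial handles}

Let $E$ be a $G$--cover of $S$. The \emph{complex of trivial handles} $\cT(S,E)$ has a $p$--simplex for each system of $p+1$ disjoint one--holed tori, attached to a fixed interval in $\partial S$, over which $E$ is trivial. Theorem~\ref{stabthm} is a consequence of the following.

\begin{theorem}\label{connthm}
Let $k \geq -1$, $r \geq 1$ and $g \geq 2k+|G|+3$. For every $G$--cover $E$ of $S_g^r$, the complex $\cT(S_g^r,E)$ is $k$--acyclic.
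\end{theorem}

\bn Our method comes from Minahan's proof that the complex of homologous curves is highly acyclic~\cite{Minahan}. He places that complex inside a contractible one and filters the difference by a weight. The descending links are complexes on smaller surfaces, and he controls them by comparison with a complex of nonseparating arcs. We likewise place $\cT(S,E)$ inside a larger complex, which also contains nonseparating arcs. Each arc is labeled by an element of $G$, and we remove the arcs one label at a time. The descending links are smaller copies of the complex under study.

\p{Comparing Theorem~\ref{stabthm} to Putman's theorem} Putman~\cite{PutmanPartial} introduced a complex of trivial handles and proved stability for $g \geq (|G|+2)k + O(|G|)$. He finds a trivial handle by the pigeonhole principle, which costs about $|G|$ units of genus in each homological degree. In our argument only one label is in play at any time, and three arcs with the same label already span a trivial handle. The order of $G$ therefore enters only through the number of stages. Landesman and Levy~\cite{LL} also remove operators one at a time, in Koszul complexes for braid groups.

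We do not know whether our range is optimal. The slope for $G=1$ is known to be $2/3$; see~\cite{HVW}.

\begin{question}
Does Theorem~\ref{mainthm} hold for $g \geq \frac{3}{2}k + c(G)$, for some constant $c(G)$?
\end{question}

\subsection{Outline of the paper} The argument has three parts.
\begin{itemize}
\item The proof of Theorem~\ref{connthm} (Sections~\ref{arcsection} and~\ref{handlesection}).
\item The proof of Theorem~\ref{stabthm} (Section~\ref{stabsection}).
\item The proof of Theorem~\ref{mainthm} (Sections~\ref{tubesection} and~\ref{finalsection}).
\end{itemize}

\p{Section~\ref{termsection}} We fix notation and define the moduli spaces.

\p{Section~\ref{arcsection}} We build complexes of labeled arcs and trivial handles, and show that the largest one is highly acyclic.

\p{Section~\ref{handlesection}} We remove the labels one at a time.

\p{Section~\ref{stabsection}} We run the stability spectral sequence.

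\p{Section~\ref{tubesection}} We show that attaching a tube acts unipotently on the stable homology of connected covers.

\p{Section~\ref{finalsection}} We cap off the boundary and identify the stable homology.

\section{Some terminology and moduli spaces}\label{termsection}

Homology has integer coefficients unless we say otherwise. If $X$ is a semi--simplicial set, then $\tC_*(X)$ is its augmented chain complex, with the empty simplex in degree $-1$. We call $X$ \emph{$k$--acyclic} if $\tHH_j(X) = 0$ for all $j \leq k$. Thus $(-1)$--acyclic means nonempty, and $\tHH_j(X) = 0$ for every $X$ when $j \leq -2$.

\p{Moduli spaces} Let $P$ be a $G$--cover of $\partial S$, with a fixed classifying map. We set
\begin{displaymath}
\cM(S,P) = \Map_\partial(S,BG) \hq \Diff_\partial(S).
\end{displaymath}
Suppose that $\partial S \neq \emptyset$. Let $\Cov(S,P)$ be the finite set of isomorphism classes of $G$--covers $E$ of $S$ with an identification $E|_{\partial S} = P$. The components of $\Map_\partial(S,BG)$ are contractible, and so are those of $\Diff_\partial(S)$ by~\cite{ES}. Hence
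\begin{equation}\label{borel}
\cM(S,P) \simeq \Cov(S,P) \hq \Mod(S).
\end{equation}

When $S = S_g^r$ and $P = \partial S \times G$, we write $\cM_g^r$ for $\cM(S,P)$. The boundary components $\partial_1, \ldots, \partial_r$ are numbered. We write $\cN_g^r \subseteq \cM_g^r$ for the union of the components that parametrize connected covers. For $g \geq 2$, the space $\cN_g^0$ is the homotopy type of $M_g(G)$.

\p{Gluing} A cobordism carrying a $G$--cover can be glued to $\partial S$, and this gives a map of moduli spaces. The homotopy class of the map depends only on the isomorphism class of the cobordism with its cover, relative to the boundary.

\p{Stabilization} Fix an interval $J$ in $\partial_1$ and a trivialization of $P$ over $J$. Let $T = S_1^1$. The map $\sigma: \cM(S_{g-1}^r,P) \to \cM(S_g^r,P)$ is boundary connected sum along $J$ with $T$, where $T$ carries the trivial cover. A cover is connected if and only if its stabilization is.

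\section{Complexes of arcs and handles}\label{arcsection}

The goal of this section is to define a family of complexes $\cZ_A(\Sigma)$ indexed by the subsets $A \subseteq G$. The smallest is the complex of trivial handles. Lemma~\ref{toplemma} says that the largest is highly acyclic.

\p{Marked surfaces} We give $\partial S$ the boundary orientation. A \emph{marked surface} $\Sigma = (S,E,I_0,I_1,J)$ consists of:
\begin{itemize}
\item a compact, connected, oriented surface $S$ with a $G$--cover $E$;
\item three disjoint intervals $I_0, I_1, J \subseteq \partial S$; and
\item trivializations of $E$ over $I_0$ and $I_1$.
\end{itemize}
We require that $J$ \emph{follows} $I_\epsilon$ for some $\epsilon \in \{0,1\}$. This means that there is a positively oriented path in $\partial S$, from the end of $I_\epsilon$ to the start of $J$, whose interior misses all three intervals. Let $\nu(\Sigma) \in \{1,2\}$ be the number of boundary components that meet $I_0 \cup I_1$. The \emph{complexity} of $\Sigma$ is
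\begin{displaymath}
\beta(\Sigma) = 2g(S) + \nu(\Sigma).
\end{displaymath}

\p{Arc systems} An \emph{arc} is a properly embedded arc from the interior of $I_0$ to the interior of $I_1$. Parallel transport along an arc compares the two trivializations of $E$. This gives an element of $G$, which we call the \emph{label} of the arc. An \emph{arc system} is a sequence $(\alpha_1,\ldots,\alpha_a)$ of disjoint arcs such that:
\begin{itemize}
\item the complement of the arcs in $S$ is connected; and
\item the endpoints occur in the order $\alpha_1, \ldots, \alpha_a$ along both $I_0$ and $I_1$.
\end{itemize}
These are the \emph{disordered} systems of Harr, Vistrup and Wahl. Parallel arcs would meet the two intervals in opposite orders. Let $\cD(\Sigma)$ be the semi--simplicial set of isotopy classes of arc systems. It does not depend on $E$ or $J$. We use the following theorem.

\begin{lemma}[{\cite[Section 2]{HVW}}]\label{hvwlemma}
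The complex $\cD(\Sigma)$ is $k$--connected whenever $\beta(\Sigma) \geq 3k+5$.
\end{lemma}

\p{Cutting} Let $\rho = (\alpha_1,\ldots,\alpha_a)$ be a nonempty arc system. Define $\Sigma_\rho$ by cutting $S$ along every arc of $\rho$ and replacing each $I_\epsilon$ by its part preceding $\alpha_1$. The interval $J$ is unchanged, and the cover and trivializations are inherited.

\begin{lemma}\label{cutlemma}
The tuple $\Sigma_\rho$ is a marked surface, and $\beta(\Sigma_\rho) = \beta(\Sigma) - a$.
\end{lemma}

\begin{proof}
By cutting along the last arc first, we reduce to the case of a single arc $\alpha$. Let $I_0'$ and $I_1'$ be the new intervals. The oriented boundary of the cut surface runs through $I_0'$, then along $\alpha$, and then through the remainder of $I_1$. The same holds with the indices exchanged. So if $J$ follows $I_\epsilon$ in $\Sigma$, then it follows $I_{1-\epsilon}'$ in $\Sigma_\alpha$.

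If $\nu(\Sigma) = 1$, the cut divides one boundary circle into two, one containing $I_0'$ and the other containing $I_1'$. The genus drops by one and $\nu$ becomes $2$. If $\nu(\Sigma) = 2$, the cut merges two boundary circles. The genus is unchanged and $\nu$ becomes $1$.
\end{proof}

\p{Handles} Fix an interval in $\partial T$. A \emph{handle} is an orientation--preserving embedding $T \to S$ that sends this interval into the interior of $J$, and sends the rest of $T$ into the interior of $S$. A handle is \emph{trivial} if $E$ pulls back to a trivial cover of $T$. Disjoint handles are ordered by their positions along $J$.

\p{The complexes $\cZ_A(\Sigma)$} Let $A \subseteq G$. A $p$--simplex of $\cZ_A(\Sigma)$ is an isotopy class of sequences
\begin{displaymath}
(\alpha_1,\ldots,\alpha_a;h_1,\ldots,h_b), \qquad a + b = p+1,
\end{displaymath}
of pairwise disjoint objects such that:
\begin{itemize}
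\item $(\alpha_1,\ldots,\alpha_a)$ is an arc system whose labels lie in $A$; and
\item $h_1,\ldots,h_b$ are trivial handles, listed in order along $J$.
\end{itemize}
The face maps delete entries. The complex $\cZ_\emptyset(\Sigma)$ depends only on $S$, $E$ and $J$. It is the complex $\cT(S,E)$ of the introduction.

We will use a standard consequence of isotopy extension. The ways to enlarge a given system, up to isotopy, correspond bijectively to isotopy classes of systems in the surface obtained by cutting along it. Also, regluing gives a semi--simplicial map $\cZ_A(\Sigma_\rho) \to \cZ_A(\Sigma)$ for every arc system $\rho$.

\begin{lemma}\label{toplemma}
If $\beta(\Sigma) \geq 3k+5$, then $\cZ_G(\Sigma)$ is $k$--acyclic.
\end{lemma}

\begin{proof}
Filter $\tC_*(\cZ_G(\Sigma))$ by the number $b \geq 0$ of handles in a simplex. The $b$th graded piece is a direct sum over the systems of $b$ trivial handles. Each summand is the augmented chain complex of $\cD$ for the complement of the handles, shifted up by $b$. This complement has genus $g(S)-b$ and the same value of $\nu$. Since
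\begin{displaymath}
\beta(\Sigma) - 2b \geq 3(k-b)+5,
\end{displaymath}
Lemma~\ref{hvwlemma} shows that no graded piece has homology in degrees at most $k$.
\end{proof}

\section{The complex of trivial handles}\label{handlesection}

We now prove Theorem~\ref{connthm}. We first describe the descending links that appear when one label is removed. We then show that cutting along three arcs with the same label kills every homology class. An induction combines the two facts.

\begin{lemma}\label{linklemma}
Let $A \subseteq G$, let $c \in G \setminus A$, and let $A^+ = A \cup \{c\}$. Suppose that:
\begin{enumerate}[label=(\roman*)]
\item $\tHH_k(\cZ_{A^+}(\Sigma)) = 0$; and
\item $\tHH_{k-p}(\cZ_A(\Sigma_\rho)) = 0$ for every $p \geq 1$ and every system $\rho$ of $p+1$ arcs.
\end{enumerate}
Then $\tHH_k(\cZ_A(\Sigma))$ is generated by the images of the groups $\tHH_k(\cZ_A(\Sigma_\alpha))$, where $\alpha$ ranges over the nonseparating arcs with label $c$.
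\end{lemma}

\begin{proof}
Let $Q_* = \tC_*(\cZ_{A^+}(\Sigma))/\tC_*(\cZ_A(\Sigma))$. It has a basis consisting of the simplices that contain an arc with label $c$. The \emph{tail} of such a simplex is the arc system formed by its first arc with label $c$ and all later arcs. The \emph{weight} of the simplex is the number of arcs in its tail.

Deleting an entry outside the tail leaves the tail unchanged. Deleting an arc of the tail either lowers the weight or produces a simplex of $\cZ_A(\Sigma)$. The weight therefore filters $Q_*$ by subcomplexes.

A simplex with tail $\rho$ is obtained from $\rho$ by adding trivial handles and by adding earlier arcs with labels in $A$. These added entries form a possibly empty simplex of $\cZ_A(\Sigma_\rho)$. So the graded piece of weight $p+1$ is isomorphic to
\begin{displaymath}
\bigoplus_\rho \tC_{*-p-1}(\cZ_A(\Sigma_\rho)),
\end{displaymath}
where $\rho$ ranges over the tails with $p+1$ arcs. By (ii), the pieces with $p \geq 1$ have no homology in degree $k+1$. Hence the subcomplex of weight one surjects onto $\HH_{k+1}(Q_*)$. By (i), the connecting map $\HH_{k+1}(Q_*) \to \tHH_k(\cZ_A(\Sigma))$ is surjective. The composite
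\begin{displaymath}
\bigoplus_\alpha \tHH_k(\cZ_A(\Sigma_\alpha)) \to \HH_{k+1}(Q_*) \to \tHH_k(\cZ_A(\Sigma))
\end{displaymath}
sends a cycle to the boundary of its cone with vertex $\alpha$. Up to sign, this is the map induced by regluing.
\end{proof}

\begin{lemma}\label{threelemma}
Let $\rho = (\alpha_1,\alpha_2,\alpha_3)$ be an arc system whose three arcs have the same label. For every $A \subseteq G$, the map $\tC_*(\cZ_A(\Sigma_\rho)) \to \tC_*(\cZ_A(\Sigma))$ is chain nullhomotopic.
\end{lemma}

\begin{proof}
Suppose that $J$ follows $I_\epsilon$. Let $\Gamma \subseteq S$ be the union of:
\begin{itemize}
\item the three arcs;
\item the parts of $I_0$ and $I_1$ lying between $\alpha_1$ and $\alpha_3$; and
\item the positive boundary path from the endpoint of $\alpha_3$ in $I_\epsilon$ to the start of $J$.
\end{itemize}
Collapsing the boundary segments turns $\Gamma$ into a ribbon graph with two vertices and three edges. The edges have the same cyclic order at both vertices. So a regular neighborhood $N$ of $\Gamma$ has genus one and one boundary component. The three labels agree, so $E$ has trivial monodromy around every loop in $\Gamma$. Hence $N$ contains a trivial handle $h_0$ attached to an initial segment of $J$.

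In the cut surface, $\Gamma$ lies in the boundary and misses the interiors of the three marked intervals. Every simplex of $\cZ_A(\Sigma_\rho)$ can therefore be pushed off $N$, uniquely up to isotopy. Its handles then come after $h_0$ along $J$. The assignment
\begin{displaymath}
(\gamma_1,\ldots,\gamma_a;h_1,\ldots,h_b) \mapsto (-1)^a(\gamma_1,\ldots,\gamma_a;h_0,h_1,\ldots,h_b)
\end{displaymath}
is the required nullhomotopy.
\end{proof}

\begin{prop}\label{descentprop}
Let $A \subseteq G$ and let $j = |G \setminus A|$. If $\beta(\Sigma) \geq 4k+2j+6$, then $\tHH_k(\cZ_A(\Sigma)) = 0$.
\end{prop}

\begin{proof}
We induct on $j$, and for fixed $j$ we induct on $k$. The statement is taken over all marked surfaces at once.

\p{Base cases} There is nothing to prove if $k \leq -2$. If $j = 0$ and $k \geq -1$, then $4k+6 \geq 3k+5$, and Lemma~\ref{toplemma} applies.

\p{The inductive step} Let $j \geq 1$ and $k \geq -1$. Choose $c \in G \setminus A$ and set $A^+ = A \cup \{c\}$.

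\p{Claim} Lemma~\ref{linklemma} applies to every marked surface $\Sigma'$ with $\beta(\Sigma') \geq 4k+2j+4$.

\p{Proof of claim} We have $\beta(\Sigma') \geq 4k+2(j-1)+6$, so hypothesis (i) holds by induction on $j$. Let $\rho$ be a system of $p+1$ arcs in $\Sigma'$ with $p \geq 1$. Lemma~\ref{cutlemma} gives
\begin{displaymath}
\beta(\Sigma'_\rho) \geq 4k+2j+3-p \geq 4(k-p)+2j+6.
\end{displaymath}
So hypothesis (ii) holds by induction on $k$. This proves the claim.

\medskip
Now suppose that $\beta(\Sigma) \geq 4k+2j+6$. The claim applies to $\Sigma$, and also to every marked surface obtained from $\Sigma$ by cutting along one or two arcs. Apply Lemma~\ref{linklemma} three times in succession, always with the label $c$. At each step the new arc precedes the earlier ones along both intervals, and it is nonseparating in their complement. Hence $\tHH_k(\cZ_A(\Sigma))$ is generated by the images of the groups $\tHH_k(\cZ_A(\Sigma_\rho))$, where $\rho$ ranges over systems of three arcs with label $c$. All these images vanish by Lemma~\ref{threelemma}.
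\end{proof}

\begin{proof}[Proof of Theorem~\ref{connthm}]
Choose $I_0$ and $I_1$ in the boundary component containing $J$, so that $J$ follows $I_0$. Choose any trivializations over them. The resulting marked surface has
\begin{displaymath}
\beta(\Sigma) = 2g+1 \geq 4k+2|G|+7.
\end{displaymath}
Apply Proposition~\ref{descentprop} with $A = \emptyset$ in every degree at most $k$.
\end{proof}

\section{Homological stability}\label{stabsection}

We now deduce Theorem~\ref{stabthm} by the usual spectral sequence argument; compare~\cite{HV,RWW}. We treat all covers at once, so we do not need the stabilizer of a cover to act transitively on trivial handles.

\begin{proof}[Proof of Theorem~\ref{stabthm}]
Write $S = S_g^r$, and write $\cM_h = \cM(S_h^r,P)$ for every $h$. We induct on $k$.

\p{The resolution} Let $X_p$ be the set of pairs consisting of a cover $E \in \Cov(S,P)$ and a $p$--simplex of $\cT(S,E)$. Let $\cR_p = X_p \hq \Mod(S)$. By~\eqref{borel}, these spaces form a semi--simplicial space augmented over $\cR_{-1} = \cM_g$. By Theorem~\ref{connthm}, the augmented spectral sequence
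\begin{displaymath}
E^1_{p,q} = \HH_q(\cR_p), \qquad p \geq -1,
\end{displaymath}
has $E^\infty_{p,q} = 0$ for $p+q \leq k$.

\p{The first page} Let $p \leq g-1$. The group $\Mod(S)$ acts transitively on isotopy classes of systems of $p+1$ disjoint handles. The stabilizer of a system is the mapping class group of its complement. If the handles are trivial, then the trivialization over $J$ extends uniquely over them. So covers of $S$ that are trivial over the handles correspond bijectively to covers of the complement that extend $P$. Hence $\cR_p \simeq \cM_{g-p-1}$.

Every face map $\cR_p \to \cR_{p-1}$ is homotopic to $\sigma$. Indeed, any two of them differ by a diffeomorphism that braids the handles. This diffeomorphism is supported in a neighborhood of the union of the handles and $J$, where the cover is trivialized. It therefore fixes the class of the cover and commutes with the mapping class group of the complement. It follows that $d^1: E^1_{p,q} \to E^1_{p-1,q}$ is $\sigma$ for $p$ even and $0$ for $p$ odd.

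\p{The second page} The groups $E^2_{-1,k}$ and $E^2_{0,k}$ are the cokernel and the kernel of the map in the theorem. They support no further differentials, and they vanish on the last page. The differentials that hit them come from groups $E^2_{p,k-i}$ with $1 \leq i \leq k$ and $p \in \{i,i+1\}$. It suffices to show that these groups vanish.

If $p$ is even, then $E^2_{p,k-i}$ is the kernel of $\sigma$ with target $\HH_{k-i}(\cM_{g-p})$. If $p$ is odd, it is the cokernel of $\sigma$ with target $\HH_{k-i}(\cM_{g-p-1})$. When $i=1$, the genus of the target is $g-2$ in both cases. When $i \geq 2$, it is at least $g-i-2$. So this genus is always at least
\begin{displaymath}
g - 2i \geq 2(k-i)+|G|+3,
\end{displaymath}
and the group vanishes by induction.
\end{proof}

\p{Stable homology} For $r \geq 1$, let
\begin{displaymath}
\bH_k^r = \operatorname*{colim}_{g} \HH_k(\cN_g^r),
\end{displaymath}
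where the colimit is taken along $\sigma$. The map $\sigma$ preserves both the connected and the disconnected covers. Theorem~\ref{stabthm} therefore gives
\begin{equation}\label{range}
\HH_k(\cN_g^r) \xrightarrow{\ \cong\ } \bH_k^r \qquad \text{for } g \geq 2k+|G|+2.
\end{equation}

\section{Tubes}\label{tubesection}

In this section we fix $r \geq 1$ and $S = S_g^r$, and all covers are trivialized over $\partial S$. Our goal is Proposition~\ref{tubeprop}, which says that attaching a tube between any two boundary sheets of a connected cover is invertible on stable homology.

\p{Sheets} A \emph{sheet} is a component $\xi = \partial_i \times \{h\}$ of $\partial S \times G$. The \emph{base sheet} is $\xi_0 = \partial_1 \times \{1\}$.

\p{Capping} Gluing discs with the trivial cover to the last $M$ boundary components gives a map $\cM_g^{r+M} \to \cM_g^r$. Its homotopy fiber over a cover $E$ of $S$ is the space $F_M(E)$ of $M$ distinct, ordered points in the interior of $S$, each equipped with a nonzero tangent vector and a lift to $E$.

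\p{Adding a hole} Let $\xi$ be a sheet over $\partial_i$. We define
\begin{displaymath}
s_\xi: \cM_g^{r+M} \to \cM_g^{r+M+1}
\end{displaymath}
as follows. Attach a collar to $\partial_i$, remove a disc from the collar, and use $\xi$ to trivialize the cover over the new boundary circle, which is numbered last. This is a map over $\cM_g^r$. On fibers it adds a point close to $\partial_i$, lifted to the sheet $\xi$. A power such as $(s_\xi - s_\eta)^N$ denotes a composite of $N$ differences of the induced maps on homology.

\begin{lemma}\label{simplelemma}
Suppose that the sheets $\xi$ and $\eta$ are joined in $E$ by a lift of an embedded arc $\gamma \subseteq S$. Then
\begin{displaymath}
(s_\xi - s_\eta)^{M+1}: \HH_*(F_M(E)) \to \HH_*(F_{2M+1}(E))
\end{displaymath}
is zero for every $M \geq 0$.
\end{lemma}

\begin{proof}
Let $F \subseteq F_M(E)$ be the subspace of configurations that miss a closed collar of $\partial S$. The inclusion is a homotopy equivalence. Take disjoint parallel copies $\gamma_0,\ldots,\gamma_M: [0,1] \to S$ of $\gamma$, shortened so that their endpoints lie in the interior of the collar. Lift each copy to a path from the sheet $\xi$ to the sheet $\eta$, and frame it by its tangent vectors.

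Let $V_i \subseteq F$ be the open set of configurations that miss $\gamma_i$. A configuration has only $M$ points, so the sets $V_0,\ldots,V_M$ cover $F$. Let
\begin{displaymath}
Y = \left\{(x,t_0,\ldots,t_M) \in F \times [0,1]^{M+1} : \text{for each } i, \text{ either } x \in V_i \text{ or } t_i \in \{0,1\}\right\}.
\end{displaymath}
Adding the points $\gamma_0(t_0),\ldots,\gamma_M(t_M)$ to $x$ defines a map $Y \to F_{2M+1}(E)$. At a corner of the cube, this map is homotopic to the corresponding composite of the maps $s_\xi$ and $s_\eta$. This holds because the configurations of new points in the collar, on prescribed sheets, form a path connected space.

Let $d = [0]-[1]$, a $0$--chain in $[0,1]$, and let $e$ be the cellular $1$--chain with $\partial e = d$. Let $K_*$ be the chain complex spanned by the tensors $\tau \otimes p_0 \otimes \cdots \otimes p_M$ such that:
\begin{itemize}
\item $\tau$ is a singular simplex of $F$ that lies in at least one $V_i$; and
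\item each $p_i$ is $d$ or $e$, and $p_i = e$ only if $\tau$ lies in $V_i$.
\end{itemize}
The cross product is a chain map $K_* \to C_*(Y)$. Filter $K_*$ by the dimension of $\tau$. The summand of the associated graded complex belonging to $\tau$ is a tensor product of free complexes. At least one factor is the acyclic complex spanned by $e$ and $d$. So $K_*$ is acyclic.

Every class in $\HH_*(F)$ is represented by a cycle $z$ whose simplices each lie in some $V_i$. Then $z \otimes d \otimes \cdots \otimes d$ is a cycle of $K_*$, and hence a boundary. Its image in $F_{2M+1}(E)$ represents $(s_\xi - s_\eta)^{M+1}[z]$.
\end{proof}

\begin{lemma}\label{fiberlemma}
Let $E$ be connected, let $\xi$ and $\eta$ be sheets, and let $M \geq 0$. For all sufficiently large $N$, the map $(s_\xi - s_\eta)^N$ is zero on $\HH_*(F_M(E))$.
\end{lemma}

\begin{proof}
Every path in $S$ with endpoints in $\partial S$ is homotopic to a concatenation of embedded arcs and boundary paths. Since $E$ is connected, there are sheets $\xi = \eta_0, \eta_1, \ldots, \eta_L = \eta$ such that consecutive sheets are joined by lifts of embedded arcs. Set $D_j = s_{\eta_{j-1}} - s_{\eta_j}$, so that $s_\xi - s_\eta = D_1 + \cdots + D_L$.

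Let $N > LM$ and expand the $N$th power. Each resulting word contains some $D_j$ at least $M+1$ times. Adding points near the boundary in a different order changes the map only by a homotopy and a renumbering of the new points. So we may reorder the word so that $D_j^{M+1}$ is applied first. The word then vanishes by Lemma~\ref{simplelemma}.
\end{proof}

\begin{lemma}\label{totallemma}
Let $\xi$ and $\eta$ be sheets and let $k \geq 0$. For all sufficiently large $N$, the map
\begin{displaymath}
(s_\xi - s_\eta)^N: \HH_k(\cN_g^r) \to \HH_k(\cN_g^{r+N})
\end{displaymath}
is zero.
\end{lemma}

\begin{proof}
For each $M$, give $\HH_k(\cN_g^{r+M})$ the Serre filtration for the capping map to $\cN_g^r$. The maps $s_\xi$ and $s_\eta$ are maps over this base. So any linear combination of their composites acts on the Serre spectral sequences and preserves the filtrations.

There are only finitely many covers of $S$. By Lemma~\ref{fiberlemma}, for each $M$ some power of $s_\xi - s_\eta$ is zero on the homology of every fiber $F_M(E)$. This power is zero on the second page, so it lowers the filtration by one. The filtration of $\HH_k$ runs from $0$ to $k$. Starting from $M=0$ and composing $k+1$ such powers gives the zero map.
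\end{proof}

\p{Attaching tubes} Let $u$ be the map that glues a pair of pants, with the trivial cover, to $\partial_1$ and to the last boundary component. Its third boundary circle becomes the new $\partial_1$. For a sheet $\xi$, set
\begin{displaymath}
t_\xi = u \circ s_\xi: \cN_g^r \to \cN_{g+1}^r.
\end{displaymath}
This map attaches a collar to $\partial S$ and then adds a tube with both feet in the collar. The cover is extended over the tube so that $\xi_0$ is joined to $\xi$. In particular, $t_{\xi_0} \simeq \sigma$.

The cover is trivial over the collar. So a cobordism made of a collar with several such tubes does not depend, up to isomorphism, on the positions of the feet. This has two consequences:
\begin{itemize}
\item the maps $t_\xi$ commute with one another up to homotopy; and
\item $u^N \circ s_{\eta_N} \circ \cdots \circ s_{\eta_1} \simeq t_{\eta_N} \circ \cdots \circ t_{\eta_1}$ for any sheets $\eta_1,\ldots,\eta_N$.
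\end{itemize}

\begin{prop}\label{tubeprop}
For every sheet $\xi$, the map $t_\xi$ induces an automorphism of $\bH_k^r$.
\end{prop}

\begin{proof}
The map $t_\xi$ commutes with $\sigma$, so it induces an endomorphism $\bar t$ of $\bH_k^r$. The endomorphism induced by $\sigma$ is the identity. Let $z \in \HH_k(\cN_g^r)$. For large $N$, Lemma~\ref{totallemma} gives
\begin{displaymath}
(\sigma - t_\xi)^N z = u^N (s_{\xi_0} - s_\xi)^N z = 0.
\end{displaymath}
Thus $1 - \bar t$ is locally nilpotent, and so $\bar t$ is invertible.
\end{proof}

\section{The homology of $M_g(G)$}\label{finalsection}

We now use Proposition~\ref{tubeprop} twice: first to remove the boundary, and then to identify the stable homology.

\subsection{Capping boundary components}

\begin{lemma}\label{caplemma}
Let $r \geq 1$ and $g \geq 2k+|G|+2$. Capping any one boundary component induces an isomorphism $\HH_k(\cN_g^{r+1}) \to \HH_k(\cN_g^r)$.
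\end{lemma}

\begin{proof}
After renumbering, we may assume that the last component is capped. Capping is then a left inverse to $s = s_{\xi_0}: \cN_g^r \to \cN_g^{r+1}$, so it suffices to treat $s$.

Both $s$ and $u: \cN_g^{r+1} \to \cN_{g+1}^r$ commute with $\sigma$ up to homotopy, and $u \circ s \simeq \sigma$. The composite $s \circ u$ glues a four--holed sphere with the trivial cover to $\partial_1$ and $\partial_{r+1}$. So it is homotopic to $t_\eta$, where $\eta = \partial_{r+1} \times \{1\}$. By Proposition~\ref{tubeprop}, both composites are isomorphisms on stable homology. Hence $s: \bH_k^r \to \bH_k^{r+1}$ is an isomorphism, and the lemma follows from~\eqref{range}.
\end{proof}

\bn For the last boundary component we follow the method of Randal-Williams~\cite{RW}.

\begin{lemma}\label{closedlemma}
If $g \geq 2k+|G|+2$, then capping induces an isomorphism $\HH_k(\cN_g^1) \to \HH_k(\cN_g^0)$.
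\end{lemma}

\begin{proof}
For a cover $E$ of $S_g$, the spaces $F_{p+1}(E)$ with $p \geq 0$ form a semi--simplicial space whose face maps forget points. Its simplices are the tuples of vertices that lie over pairwise distinct points of $S_g$, which is an open condition. Any finite set of vertices has a common neighbor. By the theorem on topological flag complexes~\cite[Theorem 6.2]{GRWstable}, the realization is weakly contractible. Applying this fiberwise over $\cN_g^0$ gives a spectral sequence
\begin{displaymath}
E^1_{p,q} = \HH_q(\cN_g^{p+1}) \Rightarrow \HH_{p+q}(\cN_g^0), \qquad p \geq 0,
\end{displaymath}
in which the face maps are capping maps.

Let $q \leq k$. By Lemma~\ref{caplemma}, every face map in the $q$th row is an isomorphism. That row is therefore the chain complex of a local system on the semi--simplicial set with one simplex in each dimension. This semi--simplicial set is contractible. Hence $E^2_{0,q} = \HH_q(\cN_g^1)$, and $E^2_{p,q} = 0$ for $p > 0$. The lemma follows.
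\end{proof}

\subsection{Completing the proof of Theorem~\ref{mainthm}}

Let $\cM = \bigsqcup_g \cM_g^1$ and $\cN = \bigsqcup_g \cN_g^1$. The cover is trivialized over the whole boundary circle, so boundary connected sum makes $\cM$ a homotopy commutative monoid. The subspace $\cN$ is an ideal. We write $\pi_0$ for $\pi_0(\cM)$, and we regard $\sigma$ and the maps $t_\xi$ as multiplication by elements of $\pi_0$.

We use the following theorem. It combines Galatius and Randal-Williams's result on monoids of surfaces~\cite{GRWmonoids} with the computation of the cobordism category~\cite{GMTW} and the group completion theorem~\cite{MS}. We state it for the tangential structure given by an orientation and a map to $BG$.

\begin{lemma}[\cite{GRWmonoids}]\label{grwlemma}
The Pontryagin--Thom construction induces an isomorphism
\begin{displaymath}
\HH_*(\cM)[\pi_0^{-1}] \cong \HH_*\left(\Omega^\infty(\MTSO(2) \wedge BG_+)\right),
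\end{displaymath}
which is natural in $G$.
\end{lemma}

\begin{lemma}\label{localizelemma}
The natural map $\HH_*(\cN)[\sigma^{-1}] \to \HH_*(\cM)[\pi_0^{-1}]$ is an isomorphism.
\end{lemma}

\begin{proof}
The group $\HH_k(\cN)[\sigma^{-1}]$ is graded by genus, and each graded piece is a copy of $\bH_k^1$. By Proposition~\ref{tubeprop}, each $t_\xi$ acts invertibly on it.

Let $m \in \pi_0$ be represented by a cover $E$ of $S = S_h^1$. Let $\bar m$ be the same cover with the orientation of $S$ reversed. The product $m \bar m$ is represented by the restriction of $E \times [0,1]$ to the boundary of the handlebody $S \times [0,1]$, with a disc removed. This handlebody is a ball with $2h$ one--handles, and the cover is trivial over the ball. So $m \bar m$ is a product of $2h$ elements of the form $t_\xi$. It follows that $m$ acts invertibly, and hence that $\HH_*(\cN)[\sigma^{-1}] = \HH_*(\cN)[\pi_0^{-1}]$.

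Finally, the product of all the $t_\xi$ is a connected cover, so multiplication by it maps $\cM$ into $\cN$. Therefore $\HH_*(\cN) \to \HH_*(\cM)$ becomes an isomorphism after inverting $\pi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $g \geq 2k+|G|+2$, and let $C$ be a component of $\cN_g^0$. Apply Lemma~\ref{closedlemma} in degrees $0$ and $k$. It shows that $C$ is the image of a unique component $C^1$ of $\cN_g^1$, and that $\HH_k(C^1) \cong \HH_k(C)$.

Next apply~\eqref{range} and Lemmas~\ref{grwlemma} and~\ref{localizelemma}, again in degrees $0$ and $k$. They show that the Pontryagin--Thom map identifies $\HH_k(C^1)$ with the $k$th homology of one component of $\Omega^\infty(\MTSO(2) \wedge BG_+)$. All components of an infinite loop space are homotopy equivalent, so (a) follows.

These isomorphisms are natural for the homomorphism $G \to 1$, and our range for $G$ is contained in the range for the trivial group. They therefore identify the map $\HH_k(C) \to \HH_k(M_g)$ with the map induced by
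\begin{displaymath}
\Omega_0^\infty(\MTSO(2) \wedge BG_+) \to \Omega_0^\infty \MTSO(2).
\end{displaymath}
The same holds in all lower degrees. The reduced homology of $BG$ is annihilated by $|G|$. So $\MTSO(2) \wedge BG_+ \to \MTSO(2)$ is an equivalence of spectra after inverting $|G|$, and the displayed map is an isomorphism on $\Z[1/|G|]$--homology. This proves (b).
\end{proof}

\end{document}
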